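\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Open Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\gen}[1]{\langle #1\rangle}

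\begin{document}
\title{How to tame a fractal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed fractal defines every compact set over the ordered real vector space. We show that an $F_\sigma$ fractal of any dimension can be tame over the real field, and over any o-minimal expansion of it in a countable language. The example is a dense form of Mandelbrot's fractal percolation. It obeys a first-order zero-one law, its almost sure theory is NIP, all definable sets are Borel, and no new closed set is definable. On every definable set, Hausdorff and packing dimension agree with the dimension function of a Hrushovski construction. Hausdorff dimension is therefore definable in families and additive along the fibers of definable maps, although it takes fractional values.
\end{abstract}

\maketitle

\section{Introduction}

Miller's tameness program \cite{Mil} asks which sets can be added to the real field without losing control of the definable sets. Closed fractals are known to be among the sets that cannot. We show that there is nevertheless a tame geometry in which Hausdorff dimension takes fractional values, and that a standard random construction generates it. We state the results first in geometric terms and then in the language of model theory.

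\subsection*{For metric geometers}
Let $A\subseteq\R^n$. A set is \textbf{definable from $A$} if it can be built from $A$ and the semialgebraic sets by finitely many boolean operations, cartesian products and coordinate projections. Sumsets, distance sets, slices and radial projections of $A$ are definable from $A$. So are their closures, and everything obtained by iterating these constructions.

Fornasiero, Hieronymi and Walsberg \cite{FHW} proved that if $A$ is closed and its Hausdorff dimension exceeds its topological dimension, then every compact set is definable from $A$. They need only the order and linear maps for this. Over the field, Hieronymi and Miller \cite{HM} reach the same conclusion with Assouad dimension in place of Hausdorff dimension. Hieronymi and Walsberg \cite{HW} show that many closed fractals are logically complicated even over $(\R,<,+)$. These theorems rest on topological hypotheses, and so they leave a basic question open.
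\begin{center}
\emph{Must a Borel set of fractional dimension be wild?}
\end{center}
The best known tame dense sets, the proper real closed subfields, are of no help here. By Edgar and Miller \cite{EM}, the Borel ones have Hausdorff dimension zero. We show that the answer is no.

\begin{thmA}
Let $0<\gamma<n$. There is an $F_\sigma$ set $A\subseteq\R^n$ of Hausdorff dimension $\gamma$ with the following properties.
\begin{enumerate}
\item Every closed set definable from $A$ is semialgebraic.
\item Every set definable from $A$ is a boolean combination of $F_\sigma$ sets.
\item The theory of $(\R,<,+,\cdot,A)$ is NIP, and it is decidable if $\gamma$ is computable.
\end{enumerate}
\end{thmA}

So $A$ avoids every compact set that it possibly could. Its Borel complexity cannot be lowered for $n=1$. Indeed, a subset of $\R$ without interior that is both $F_\sigma$ and $G_\delta$ is nowhere dense, and if it has positive dimension then \cite{FHW} applies to its closure.

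We now describe $A$. Put $\alpha=n-\gamma$ and
\[
p_l=\begin{cases}2^{-\alpha}&\text{if $\alpha$ is irrational,}\\ \min\{1,2^{-\alpha+1/\sqrt l}\}&\text{if $\alpha$ is rational.}\end{cases}
\]
A dyadic cube in $\R^n$ has \textbf{level} $l$ if its side is $2^{-l}$. Retain each half-open dyadic cube of level $l\geq1$ with probability $p_l$, independently. For $0\le s<l$, let $E_{s,l}$ be the union of the closures of those cubes of level $l$ whose ancestors at levels $s+1,\dots,l$ (including the cube itself) are all retained. Set
\[
E_s=\bigcap_{l>s}E_{s,l},\qquad A=\bigcup_{s\ge0}E_s .
\]
For irrational $\alpha$, the set $E_0$ consists of one copy of Mandelbrot's fractal percolation \cite{Man} in each unit cube. We obtain $A$ by forgiving each point finitely many deletions, and we call it \textbf{dense percolation of codimension $\alpha$}. The correction for rational $\alpha$ does not change the dimension. It makes critical intersections nonempty.

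Almost every $A$ witnesses Theorem A. If $\gamma\notin\N$, then all but finitely many of the closed sets $E_s$ define every compact set by \cite{FHW}. Their union defines no new compact set at all.

Hausdorff dimension is in general badly behaved under products, slices and non-Lipschitz maps. On sets definable from $A$ it is as well behaved as the dimension of semialgebraic sets.

\begin{thmB}
Almost surely, the following hold for all sets and maps definable from $A$.
\begin{enumerate}
\item The Hausdorff and packing dimensions of a nonempty set are equal, and have the form $m-\alpha k$ with $m,k\in\N$.
\item In a definable family $(X_b)$, the function $b\mapsto\dim_HX_b$ takes finitely many values, and its level sets are definable.
\item Let $h:X\to X'$ be a surjection. Then $\dim_HX'\le\dim_HX$. If every fiber of $h$ has Hausdorff dimension $e$, then
\[
\dim_HX=\dim_HX'+e.
\]
\end{enumerate}
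\end{thmB}

The map in (3) need not be continuous. One null set is discarded for all definable sets at once, so the real parameters in a definition may be chosen after seeing $A$. When $n=1$ and $\alpha$ is irrational, the dimensions of the definable subsets of $\R$ are dense in $[0,1]$.

\subsection*{For logicians}
Fix an o-minimal expansion $\cR$ of the real field in a countable language $L$, and let $T$ be its theory. For example, $\cR$ may be the real exponential field. We prove Theorem B for all sets definable with parameters in $(\cR,A)$. Write $\rk$ for the rank given by definable closure in $T$. We consider the Hrushovski predimension
\[
\delta(C)=\rk(C)-\alpha\,|A\cap C^n|
\]
on definably closed sets $C$ of finite rank. In Section \ref{sec:theory} we write down a theory $T_\alpha$ whose $\aleph_1$-saturated models are rich for $\delta$.

\begin{thmC}
The theory $T_\alpha$ is complete, and almost surely $(\cR,A)\models T_\alpha$. Moreover:
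\begin{enumerate}
\item In a model of $T_\alpha$, the closure of every definable set is $L$-definable.
\item Every formula is equivalent to a boolean combination of formulas of the form $\exists y\in A^e\,\theta(x,y)$, with $\theta$ an $L$-formula.
\item $T_\alpha$ is NIP. It is decidable if $T$ is decidable and $\alpha$ is computable.
\end{enumerate}
\end{thmC}

As usual, $\delta$ gives rise to a dimension function $d(x/B)$, obtained by minimizing $\delta$ over finite extensions. For a set $X$ definable over $B$, let $d(X)$ be the supremum of $d(x/B)$ as $x$ ranges over $X$ in a saturated elementary extension. This number is defined purely from the first-order theory. Our main result identifies it.

\begin{thmD}
Almost surely, every set $X$ definable in $(\cR,A)$ satisfies
\[
\dim_HX=\dim_PX=d(X).
\]
\end{thmD}

The same random set realizes two classical structures. Take $n=2$. For irrational $\alpha<1$, it yields an $F_\sigma$ graph on $\R$ that satisfies the Shelah--Spencer almost sure theory of $G(N,N^{-\alpha})$. For $\alpha=1$, the structure $(\C,+,\cdot,A)$ is a rich black field in the sense of Poizat.

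Here is the idea of the proof. Let $f_1,\dots,f_k$ be smooth maps from an open subset of $\R^m$ to $\R^n$, and suppose that $(f_i)_{i\in I}$ has rank $r(I)$. The inequalities $r(I)\ge\alpha|I|$ say that $f$ describes a strong extension in Hrushovski's sense. They also make all moments of the natural measure on $\{u: f_i(u)\in A\text{ for all }i\}$ finite. We deduce that this set has dimension $m-\alpha k$, simultaneously for all members of a smooth family. Points that satisfy an unwanted further relation have smaller predimension, so they lie in sets of smaller Hausdorff dimension and form a null set. Thus a typical point realizes the extension strongly. This gives the axioms of $T_\alpha$ and the lower bound in Theorem D together.

Much of our framework comes from earlier work. Predimensions are due to Hrushovski \cite{Hru}, and their theory for real coefficients was developed by Baldwin and Shi \cite{BShi}. Baldwin and Shelah \cite{BShe} connected them to the zero-one law of Shelah and Spencer \cite{ShSp}, and our axiom (T3) is a version of their semigenericity. For $n=1$, Jalili, Khani and Pourmahdian \cite{JKP} axiomatized the abstract rich structures for $\delta$ and proved that they are NIP. Zilber \cite{Zil} found models of Poizat's coloured fields on $\C$ by other means. Zhang \cite{Zh1,Zh2} has used Hrushovski constructions to compute open cores of expansions of the real field by dense subgroups. On the probabilistic side, the strategy of controlling martingale increments on a fine net of parameters is that of Shmerkin and Suomala \cite{SS1,SS2}, who intersect powers of fractal percolation with transversal planes and algebraic varieties. We need arbitrary rank patterns, including critical ones, and we prove the required estimate directly. To our knowledge, the zero-one law, the identification of $d$ with Hausdorff dimension, and the existence of tame Borel fractals over the real field are new.

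Section \ref{sec:pre} collects background. Section \ref{sec:prob} contains all of the probability. Section \ref{sec:theory} introduces $T_\alpha$ and describes its definable sets. We prove Theorem C in Section \ref{sec:law}, and Theorems D, B and A in Section \ref{sec:dim}. Section \ref{sec:ex} gives examples.

\section{Prerequisites}\label{sec:pre}

\subsection*{Notation}
Throughout, $n\ge1$ and $0<\alpha<n$ are fixed. We write $[k]=\{1,\dots,k\}$, $\|\cdot\|$ for the maximum norm, and $\vol$ for Lebesgue measure. A \textbf{box} is a product of nondegenerate compact intervals. For $I\subseteq[k]$ we write $f_I=(f_i)_{i\in I}$. Every dimension of the empty set is $-\infty$. The language $L_A$ is $L$ with an $n$-ary predicate $A$. Unless we mention $L_A$, \emph{`$B$-definable'} means definable by an $L$-formula with parameters in $B$.

\subsection*{O-minimality}
Let $N\models T$ and $B\subseteq N$. The $L$-definable closure $\dcl$ is a pregeometry, with rank function $\rk$. We put $B\gen x=\dcl(Bx)$. The rank of a set of tuples is the rank of the set of their coordinates. A tuple $u\in N^m$ is \textbf{generic} over $B$ if $\rk(u/B)=m$. The following is standard; see \cite{vdD} for cell decomposition and dimension.

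\begin{fact}\label{fact:omin}
\begin{enumerate}
\item We have $\rk(x/B)\le r$ if and only if $x$ lies in a $B$-definable set of dimension at most $r$. Dimension is definable in families.
\item A point generic over $B$ lies in the interior of every $B$-definable set containing it. Such points are dense if $N$ is sufficiently saturated, and also if $N=\R$ and $B$ is countable.
\item Let $u$ be generic over $B$ and let $h$ be a $B$-definable map defined at $u$. On some $B$-definable open neighbourhood of $u$, the map $h$ is $C^1$ and its Jacobian has constant rank $\rk(h(u)/B)$.
\item The fibers of a definable $C^1$ map of constant rank $r$ on an open subset of $N^m$ have dimension at most $m-r$.
\end{enumerate}
\end{fact}

\subsection*{Metric dimensions}
We write $\dim_H$, $\dim_P$ and $\overline{\dim}_B$ for Hausdorff, packing and upper box dimension. See \cite{Fal} for the next fact.

\begin{fact}\label{fact:metric}
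\begin{enumerate}
\item We have $\dim_H\le\dim_P\le\overline{\dim}_B$ on bounded sets. The first two are countably stable, and Lipschitz maps increase none of them.
\item Let $S$ be a subset of a box $U\subseteq\R^m$ and let $c>0$. If the $c2^{-l}$-neighbourhood of $S$ in $U$ has volume at most $2^{-al+o(l)}$, then $\overline{\dim}_BS\le m-a$.
\item If a finite measure gives mass at most $2^{-tj+o(j)}$ to all balls of radius $2^{-j}$ centred in its support, then every set of Hausdorff dimension less than $t$ is null.
\end{enumerate}
\end{fact}

\subsection*{Percolation}
The sets $E_s$ are closed and increase with $s$. Put $\pi_l=p_1\cdots p_l$ and $\pi_0=1$. Then $2^{-\alpha}\le p_l\le1$ and $\pi_l=2^{-\alpha l+o(l)}$. If $\beta>\alpha$, or if $\beta=\alpha$ is rational, then there is a constant $K$ such that
\begin{equation}\label{eq:pi}
1/\pi_l\le K\,2^{\beta l-\sqrt l}\qquad\text{for all }l\ge0.
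\end{equation}

\section{Intersections with smooth families}\label{sec:prob}

\begin{defn}
A \textbf{chart} consists of boxes $U\subseteq\R^m$ and $P\subseteq\R^{m'}$, maps $f_1,\dots,f_k$ into $\R^n$, and a map $g$ into some Euclidean space. The maps are $C^1$ functions of $(u,b)$ on a neighbourhood of $U\times P$, and we require:
\begin{itemize}
\item[(i)] the sets $f_i(U\times P)$ are pairwise disjoint;
\item[(ii)] for every set of scalar components of $u,f_1,\dots,f_k,g$, the rank of their gradients with respect to $u$ is constant on $U\times P$;
\item[(iii)] $r(I)\ge\alpha|I|$ for all $I\subseteq[k]$.
\end{itemize}
Here $r(I)$ and $r(g,I)$ denote the ranks of $f_I$ and $(g,f_I)$ with respect to $u$. We put
\[
\delta(f)=m-\alpha k,\qquad \delta(f,g)=\min_{I\subseteq[k]}\big(r(g,I)-\alpha|I|\big),
\]
and $Z(b)=\{u\in U: f_i(u,b)\in A\text{ for all }i\}$.
\end{defn}

\begin{thm}\label{thm:chart}
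Fix a chart. Almost surely, the following hold for every $b\in P$.
\begin{enumerate}
\item $Z(b)$ is a countable union of sets of upper box dimension at most $\delta(f)$.
\item There is a nonzero finite measure $\nu$, supported on a compact subset of $Z(b)$, with two properties. If $\dim_HS<\delta(f)$, then $S$ is $\nu$-null. If $\dim_HS<\delta(f,g)$, then $\{u:g(u,b)\in S\}$ is $\nu$-null.
\end{enumerate}
\end{thm}

This is trivial for $m=0$, so assume $m\geq1$. Fix $t$ with $t=0$ or $0<t<\delta(f,g)$. Choose $\beta$ satisfying \eqref{eq:pi} such that
\begin{equation}\label{eq:beta}
r(I)\ge\beta|I|\quad\text{and}\quad r(g,I)\ge t+\beta|I|\qquad\text{for all }I\subseteq[k].
\end{equation}
If $\alpha$ is rational, we take $\beta=\alpha$. Otherwise (iii) is strict for nonempty $I$, and any $\beta$ slightly larger than $\alpha$ works. Below, $K$ denotes a constant that depends only on these data and may change from line to line.

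\subsection*{Volumes}
Suppose that some scalar components have linearly independent gradients in $u$. Then, for each $b$, the set of $u\in U$ at which they take values in a given box has volume at most $K$ times the volume of that box. This follows from the inverse function theorem and the compactness of $U\times P$.

\begin{lem}\label{lem:vol}
Put $f_0=g$. For all $b\in P$, all integers $l_0,\dots,l_k\ge0$ and all points $z_0,\dots,z_k$,
\[
\vol\{u\in U:\|f_i(u,b)-z_i\|\le2^{1-l_i}\text{ whenever }l_i\ge1\}\le K\,2^{-tl_0-\beta(l_1+\dots+l_k)}.
\]
\end{lem}
\begin{proof}
For $h\ge1$ let $S_h=\{i:l_i\ge h\}$. Working downwards from large $h$, choose $J_1\supseteq J_2\supseteq\cdots$ so that $J_h$ is a maximal set of scalar components of $(f_i)_{i\in S_h}$ with independent gradients. By (ii), this choice does not depend on the point. A component that belongs to exactly $h$ of these sets is confined to an interval of length $4\cdot2^{-h}$. So the volume is at most $K2^{-\sum_h|J_h|}$. By \eqref{eq:beta},
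\[
|J_h|\ge t\,|S_h\cap\{0\}|+\beta\,|S_h\setminus\{0\}|.
\]
Now sum over $h$.
\end{proof}

\subsection*{Moments}
For $s\le l$ and $y\in\R^n$, let $\mu_{s,l}(y)=\pi_s/\pi_l$ if the cubes of levels $s+1,\dots,l$ containing $y$ are all retained, and let $\mu_{s,l}(y)=0$ otherwise. Put
\[
W_{s,l}(u,b)=\prod_{i=1}^k\mu_{s,l}(f_i(u,b)).
\]
Fix $s_0\ge1$ such that $2^{-s_0}$ is smaller than the distance between any two of the sets $f_i(U\times P)$. For $s\ge s_0$, different indices $i$ then involve disjoint collections of cubes.

For $j\ge0$, let $\psi_j$ be a $2^j$-Lipschitz function with values in $[0,1]$ such that $\psi_j(v)=1$ for $\|v\|\le2^{-j}$ and $\psi_j(v)=0$ for $\|v\|\ge2^{1-j}$. For $b\in P$ and $z\in G:=g(U\times P)$, define
\[
Y^j_{s,l}(b,z)=\int_U\psi_j(g(u,b)-z)\,W_{s,l}(u,b)\,du.
\]

\begin{lem}\label{lem:moment}
For all even $q\ge2$, all $s_0\le s\le l$, and all $j,b,z$,
\[
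\big\|Y^j_{s,l+1}(b,z)-Y^j_{s,l}(b,z)\big\|_{L^q}\le Kq^k\,2^{-tj-\sqrt l/2}.
\]
\end{lem}
\begin{proof}
We suppress $b$. Write
\[
\Delta(u)=W_{s,l+1}(u)-W_{s,l}(u)=W_{s,l}(u)\big(V(u)-1\big),
\]
where $V(u)=W_{l,l+1}(u)$. The variable $V(u)$ has mean one, is at most $2^{\alpha k}$, and depends only on the cubes of level $l+1$ that contain the points $f_i(u)$.

Given $u_1,\dots,u_q\in U$, call two distinct indices $a,a'$ \emph{linked} if $\|f_i(u_a)-f_i(u_{a'})\|\le2^{-l}$ for some $i$. If $a$ is linked to no index, then $V(u_a)-1$ is independent of all the other factors in $\prod_{a'}\Delta(u_{a'})$, so this product has mean zero. If every index is linked to another, then at least $q/2$ indices are linked to a smaller index, or at least $q/2$ are linked to a larger one. The two cases are symmetric. Hence the $q$-th moment is at most
\begin{equation}\label{eq:mom}
2K^q\sum_{\Gamma\subseteq[q],\ |\Gamma|=q/2}\ \int_{\Omega_\Gamma}\prod_a\psi_j(g(u_a)-z)\cdot\E\prod_aW_{s,l}(u_a)\,du_1\cdots du_q,
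\end{equation}
where $\Omega_\Gamma\subseteq U^q$ is the set on which each $a\in\Gamma$ is linked to a smaller index.

Let $\lambda_{a,i}$ be the largest $h\in[l]$ such that $\|f_i(u_a)-f_i(u_{a'})\|\le2^{-h}$ for some $a'<a$. Put $\lambda_{a,i}=0$ if there is no such $h$. The cubes containing $f_i(u_a)$ whose level exceeds $\max(s,\lambda_{a,i})$ and is at most $l$ contain no point $f_i(u_{a'})$ with $a'<a$. Conditioning on one point at a time therefore gives
\[
\E\prod_aW_{s,l}(u_a)\le\prod_{a,i}\frac{\pi_s}{\pi_{\max(s,\lambda_{a,i})}}\le\prod_{a,i}\frac1{\pi_{\lambda_{a,i}}}.
\]

We integrate in $u_q$, then in $u_{q-1}$, and so on. Fix $u_1,\dots,u_{a-1}$ and $l_1,\dots,l_k\in\{0,\dots,l\}$. For each $i$ with $l_i\geq1$ there are fewer than $q$ choices of the nearby earlier point. So by Lemma \ref{lem:vol}, the set of $u_a$ with $\psi_j(g(u_a)-z)\ne0$ and $\lambda_{a,i}=l_i$ for all $i$ has volume at most $Kq^k2^{-tj-\beta\sum_il_i}$. By \eqref{eq:pi}, the integral over $u_a$ is at most
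\[
Kq^k2^{-tj}\sum_{l_1,\dots,l_k}2^{-\sqrt{l_1}-\dots-\sqrt{l_k}}\le Kq^k2^{-tj}.
\]
If $a\in\Gamma$, only terms with some $l_i=l$ occur, and we gain a factor $K2^{-\sqrt l}$. Thus \eqref{eq:mom} is at most $(Kq^k2^{-tj})^q\,2^{-q\sqrt l/2}$.
\end{proof}

\begin{lem}\label{lem:unif}
Almost surely there is $K_\omega<\infty$ such that, for all $s_0\le s\le l$, $j\ge0$, $b\in P$ and $z\in G$,
\[
\big|Y^j_{s,l+1}(b,z)-Y^j_{s,l}(b,z)\big|\le K_\omega(l+j)^k\,2^{-tj-\sqrt l/2}.
\]
\end{lem}
\begin{proof}
Put $M=\alpha k+t+2$. Given $l$ and $j$, let $\eta=2^{-M(l+j)}$. By (ii), each scalar component of each $f_i$ either does not depend on $u$ or has nowhere vanishing gradient in $u$. Partition $P\times G$ into classes of diameter at most $\eta$, so that on each class every component of the first kind stays in one half-open dyadic interval of level $l+1$. This can be done with at most $2^{M'(l+j)}$ classes, where $M'$ is an integer independent of $l$ and $j$.

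Let $(b,z)$ and $(b',z')$ be in the same class. Then $f_i(u,b)$ and $f_i(u,b')$ lie in the same cube of level $l+1$ for all $i$, unless a component of the second kind is within $K\eta$ of $2^{-l-1}\Z$ at $(u,b)$. The exceptional $u$ have volume at most $K2^l\eta$. Both $W_{s,l}$ and $W_{s,l+1}$ are bounded by $K2^{\alpha kl}$. So within a class, $Y^j_{s,l}$ and $Y^j_{s,l+1}$ vary by at most
\[
K2^{\alpha kl}(2^l+2^j)\eta\le K2^{-tj-l}.
\]
It therefore suffices to consider one representative of each class.

Apply Lemma \ref{lem:moment} with $q=2(M'+1)(l+j)$. For a given representative and a given $s$, the increment exceeds twice the bound of that lemma with probability at most $2^{-q}$. The sum of these probabilities over all representatives, all $s\le l$, and all $l,j$ is finite. By the Borel--Cantelli lemma only finitely many pairs $(l,j)$ are exceptional. For those pairs the increments are bounded, and we enlarge $K_\omega$.
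\end{proof}

\subsection*{Proof of Theorem \ref{thm:chart}}
Lemma \ref{lem:vol} gives $Y^j_{s,s}\le K2^{-tj}$. Summing the increments, we find that almost surely
\begin{equation}\label{eq:frost}
Y^j_{s,l}(b,z)\le K_\omega(1+j)^k2^{-tj}\qquad\text{for all }s_0\le s\le l\text{ and all }j,b,z.
\end{equation}
We may assume this for all rational $t\in(0,\delta(f,g))$, with $K_\omega$ depending on $t$. Replacing $g$ by the map $(u,b)\mapsto u$ gives another chart, for which $\delta(f,g)=\delta(f)$. We assume \eqref{eq:frost} for that chart as well. Replacing $g$ by $0$ and taking $t=j=0$ in Lemma \ref{lem:unif}, we get almost surely
\begin{equation}\label{eq:mass}
\Big|\int_UW_{s,l}(u,b)\,du-\vol U\Big|\le K_\omega\sum_{h\ge s}h^k2^{-\sqrt h/2}
\end{equation}
for all $s_0\le s\le l$ and $b\in P$.

We prove (2). Choose $s$ so large that the right side of \eqref{eq:mass} is at most $\frac12\vol U$. Given $b$, let $\nu$ be a weak limit point of the measures $W_{s,l}(u,b)\,du$ as $l\to\infty$. It is finite and nonzero. The sets $E_{s,l}$ are closed and decrease with $l$, so $\nu$ is supported on
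\[
Z_s(b)=\{u\in U:f_i(u,b)\in E_s\text{ for all }i\}.
\]
By \eqref{eq:frost}, the image of $\nu$ under $g(\cdot,b)$ gives mass at most $K_\omega(1+j)^k2^{-tj}$ to balls of radius $2^{-j}$ centred in $G$. The corresponding bound holds for $\nu$ itself when $t<\delta(f)$. Now (2) follows from Fact \ref{fact:metric}(3).

For (1), add parameters $w=(w_1,\dots,w_k)\in[-\epsilon,\epsilon]^{nk}$ and replace $f_i$ by $f_i+w_i$. For small $\epsilon$ this is again a chart. By \eqref{eq:mass} for this chart, almost surely, for all large $s$, the integrals
\[
\int_U\prod_i\mu_{s,l}(f_i(u,b)+w_i)\,du
\]
are bounded uniformly in $l$, $b$ and $w$. Choose $c>0$ so small that each $f_i(\cdot,b)$ is $(1/c)$-Lipschitz. If $u$ is within $c2^{-l}$ of $Z_s(b)$, then each $f_i(u,b)$ is within $2^{-l}$ of one of the cubes that make up $E_{s,l}$. The average of the integrand over $\|w\|\le2^{1-l}$ is then at least $4^{-nk}(\pi_s/\pi_l)^k$. So for large $l$, the $c2^{-l}$-neighbourhood of $Z_s(b)$ in $U$ has volume $O(\pi_l^k)$. By Fact \ref{fact:metric}(2), $\overline{\dim}_BZ_s(b)\le m-\alpha k$. Finally, $Z(b)$ is the increasing union of the sets $Z_s(b)$.\qed

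\subsection*{The predimension inequality}

\begin{lem}\label{lem:first}
Almost surely, $\rk(F)\ge\alpha|F|$ for every finite $F\subseteq A$.
\end{lem}
\begin{proof}
Suppose that $F\subseteq A$ has $k$ elements and rank $r<\alpha k$. By Fact \ref{fact:omin}, $F=\{f_1(u),\dots,f_k(u)\}$, where $u$ lies in a box $U\subseteq\R^r$ with rational vertices, and the $f_i$ are $\emptyset$-definable Lipschitz maps on $U$ with disjoint images. Also $F\subseteq E_s$ for some $s$ such that $2^{-s}$ is less than the distances between these images.

There are countably many choices of $(U,f,s)$, so fix one. The set $f(U)$ meets $O(2^{rl})$ products of $k$ closed cubes of level $l$. For each such product, the probability that the ancestors at levels $s+1,\dots,l$ of all $k$ cubes are retained is $(\pi_l/\pi_s)^k$. So $f(U)$ meets $E_s^k$ with probability $O(2^{rl}\pi_l^k)$. This tends to zero as $l\to\infty$.
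\end{proof}

Call $A$ \textbf{typical} if it satisfies the conclusion of Lemma \ref{lem:first}, and the conclusion of Theorem \ref{thm:chart} for every chart with $\emptyset$-definable maps and boxes with rational vertices. Since $L$ is countable, $A$ is almost surely typical. No further probability is needed.

\section{The theory $T_\alpha$}\label{sec:theory}

A \textbf{coloured model} is an $L_A$-structure $N$ such that
\begin{itemize}
\item[(T1)] $N\models T$;
\item[(T2)] $\rk(F)\ge\alpha|F|$ for every finite $F\subseteq A$.
\end{itemize}
By Fact \ref{fact:omin}(1), (T2) is a first-order scheme. We call the elements of $A\subseteq N^n$ \textbf{coloured points}, and write $A(B)=A\cap B^n$. In this section $B,C,D,E$ are $\dcl$-closed subsets of a coloured model.

\subsection*{Strong sets}
We say that $B$ is \textbf{strong} if $\rk(F/B)\ge\alpha|F|$ for all finite $F\subseteq A\setminus A(B)$. By (T2), $\dcl(\emptyset)$ is strong and has no coloured points.

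An $L$-definable set $Y\subseteq(N^n)^e$, with $e\ge1$, is \textbf{rigid} if two conditions hold.
\begin{itemize}
\item Every $y=(y_1,\dots,y_e)\in Y$ has pairwise distinct entries.
\item For every nonempty $J\subseteq[e]$, every fiber of $Y$ obtained by fixing the entries outside $J$ has dimension less than $\alpha|J|$.
\end{itemize}
Rigidity is definable in families. The elements of $Y\cap A^e$ are the \textbf{solutions} of $Y$. Note that $\{y\}$ is rigid for every $y\in N^n$.

\begin{lem}\label{lem:rigid}
\begin{enumerate}
\item A rigid set has finitely many solutions.
\item $B$ is strong if and only if all solutions of $B$-definable rigid sets have their coordinates in $B$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise there are a nonempty $J$ and an infinite sequence of solutions that agree outside $J$ and whose entries in positions from $J$ are all distinct. They lie in one fiber, of dimension $\rho<\alpha|J|$. The first $v$ of them give $v|J|$ coloured points of rank at most $v\rho+O(1)$. This contradicts (T2).

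(2) Let $y$ solve a $B$-definable rigid set, and put $J=\{a:y_a\notin B^n\}$. If $J\ne\emptyset$, then $\rk(y_J/B)<\alpha|J|$, so $B$ is not strong.

Conversely, suppose that $B$ is not strong. Choose a minimal set $\{y_1,\dots,y_e\}\subseteq A\setminus A(B)$ of rank less than $\alpha e$ over $B$. By minimality, for every nonempty $J$,
\[
\rk(y_J/By_{[e]\setminus J})=\rk(y/B)-\rk(y_{[e]\setminus J}/B)<\alpha|J|.
\]
By Fact \ref{fact:omin}(1), $y$ lies in a $B$-definable rigid set.
\end{proof}

An \textbf{intrinsic extension} of $E$ is a set obtained from $E$ by finitely many steps of the form $E'\mapsto E'\gen y$, where $y$ solves an $E'$-definable rigid set. The same steps can be applied to any larger set. So the intrinsic extensions of $\dcl(X)$ form a directed family. By Lemma \ref{lem:rigid}, their union is the smallest strong set containing $X$. We call it $\hull(X)$. It is countable if $X$ is, and it is the union of the hulls of the finite subsets of $X$. Since $N$ is ordered, Lemma \ref{lem:rigid}(1) shows that every element of $\hull(X)$ is $L_A$-definable over $X$.

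Let $B$ be strong. A \textbf{finite extension} of $B$ is a set $C\supseteq B$ of finite rank over $B$. It has finitely many \textbf{new} coloured points, that is, points of $A(C)\setminus A(B)$. We put
\[
\delta(C/B)=\rk(C/B)-\alpha|A(C)\setminus A(B)|\ \ge0.
\]
For a finite tuple $x$, let $d(x/B)$ be the infimum of $\delta(C/B)$ over the finite extensions $C$ of $B$ containing $x$.

\begin{lem}\label{lem:delta}
Let $B\subseteq D$ be strong and let $C$ be a finite extension of $B$.
\begin{enumerate}
\item $\delta(C/B)\ge\delta(C\cap D/B)+\delta(D\gen C/D)$.
\item If $C'$ is an intrinsic extension of $C$ and $C\subseteq E\subsetneq C'$, then $\delta(C'/B)<\delta(E/B)$.
\item $d(x/B)$ is the limit of $\delta(C'/B)$ along the directed family of intrinsic extensions $C'$ of $B\gen x$.
\item $d(x/D)\le d(x/B)$, and $d(xy/B)=d(x/B)+d(y/\hull(Bx))$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\rk(C/B)\ge\rk(C\cap D/B)+\rk(C/D)$. A new coloured point of $C$ either lies in $C\cap D$ or is new in $D\gen C$ over $D$.

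(2) The set $C'$ is also an intrinsic extension of $E$. A nontrivial step adds some number $v\geq1$ of new coloured entries of a solution, and it raises the rank by less than $\alpha v$.

(3) Let $C$ contain $x$, and take $D=\hull(Bx)$. By (1), $\delta(C/B)\ge\delta(C\cap D/B)$. The set $C\cap D$ has finite rank over $B$, so it lies in an intrinsic extension of $B\gen x$. Now use (2).

(4) The first claim follows from (1). So does the inequality $\ge$ in the second, on taking $D=\hull(Bx)$. For the converse, let $C'$ be a finite extension of this $D$ containing $y$. Let $v$ be a finite tuple that generates $C'$ over $D$ and includes $y$ and the new coloured points of $C'$. For all sufficiently large intrinsic extensions $C$ of $B\gen x$ we have $\rk(v/C)=\rk(v/D)$. Hence $\delta(C\gen v/B)\le\delta(C/B)+\delta(C'/D)$. Apply (3) and take the infimum over $C'$.
\end{proof}

\subsection*{The axioms}
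A \textbf{configuration} over $B$ is a pair $(U,f)$ with the following properties. The set $U\subseteq N^m$ is nonempty, open and $B$-definable. The tuple $f=(f_1,\dots,f_k)$ consists of $B$-definable $C^1$ maps $U\to N^n$ whose values at each point are pairwise distinct. For each $I\subseteq[k]$, the map $f_I$ has constant rank $r(I)\ge\alpha|I|$. We allow $k=0$, and $m=k=0$. Put
\[
\delta(f)=m-\alpha k,\qquad Z(f)=\{u\in U:f_i(u)\in A\text{ for all }i\}.
\]

Let $B$ be strong and let $u$ be a $\dcl$-basis of a finite extension $C$ over $B$. By Fact \ref{fact:omin}(3), there is a configuration $(U,f)$ over $B$ such that $u\in U$ and $f_1(u),\dots,f_k(u)$ are the new coloured points of $C$. We say that $(U,f,u)$ \textbf{describes} $C$. In this case $\delta(f)=\delta(C/B)$.

Now let $(U,f)$ be any configuration over a strong $B$, and let $u\in Z(f)$ be arbitrary. Put $I=\{i:f_i(u)\in B^n\}$. Then $\rk(u/B)\le m-r(I)$ by Fact \ref{fact:omin}(4), so
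\begin{equation}\label{eq:upper}
\delta(B\gen u/B)\le\delta(f)-\big(r(I)-\alpha|I|\big)\le\delta(f).
\end{equation}
We call $u\in Z(f)$ \textbf{free} over $B$ if $u$ is generic over $B$, the set $B\gen u$ is strong, and its new coloured points are exactly $f_1(u),\dots,f_k(u)$.

Freeness has a first-order approximation. Let $Y=(Y_u)_{u\in U}$ be an $L$-definable family of rigid sets, and let $u\in Z(f)$. For a solution $y$ of $Y_u$ and $u'\in U$, form $y(u')$ by replacing each entry of $y$ that equals some $f_i(u)$ by $f_i(u')$, and leaving the other entries alone. We call $u$ \textbf{$Y$-regular} if, for every solution $y$ of $Y_u$, we have $y(u')\in Y_{u'}$ for all $u'$ in a neighbourhood of $u$. For a set $\cY$ of such families, \textbf{$\cY$-regular} means $Y$-regular for all $Y\in\cY$.

\begin{defn}
The theory $T_\alpha$ consists of (T1), (T2) and the following scheme.
\begin{itemize}
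\item[(T3)] For every configuration $(U,f)$ and every finite set $\cY$ of $L$-definable families of rigid sets indexed by $U$, all with arbitrary parameters, $Z(f)$ has a $\cY$-regular point.
\end{itemize}
\end{defn}
Since we may shrink $U$, (T3) implies that the $\cY$-regular points are dense in $U$.

\begin{lem}\label{lem:free}
In a coloured model, let $(U,f)$ be a configuration over a strong set $B$, and let $u\in Z(f)$ be generic over $B$. Then $u$ is free over $B$ if and only if it is $Y$-regular for every $B$-definable family $Y$ of rigid sets.
\end{lem}
\begin{proof}
Suppose that $u$ is free and $y$ solves $Y_u$. By Lemma \ref{lem:rigid}, each entry of $y$ lies in $A(B)$ or is some $f_i(u)$. So the condition $y(u')\in Y_{u'}$ defines a $B$-definable set of $u'$. This set contains the generic point $u$, and hence a neighbourhood of it.

Conversely, every $B\gen u$-definable rigid set has the form $Y_u$ for a $B$-definable family of rigid sets. Let $y$ be a solution, and let $J$ be the set of $a$ such that $y_a\notin A(B)\cup\{f_1(u),\dots,f_k(u)\}$. Suppose $J\neq\emptyset$. By regularity, in an elementary extension there is $u'$ generic over $By$ with $y(u')\in Y_{u'}$. The entries of $y(u')$ outside $J$ lie in $B\gen{u'}$. Hence
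\[
\rk(y_J/B)=\rk(y_J/Bu')<\alpha|J|,
\]
which is impossible because $B$ is strong. So $J=\emptyset$. By Lemma \ref{lem:rigid}, $B\gen u$ is strong. Taking the rigid set to be a singleton shows that $B\gen u$ has no further coloured points.
\end{proof}

By Lemma \ref{lem:free}, Fact \ref{fact:omin}(2) and (T3), an $\aleph_1$-saturated model of $T_\alpha$ has the following property.
\begin{itemize}
\item[($*$)] If $(U,f)$ is a configuration over a countable strong set $B$, then every $L$-type over $B$ of a generic point of $U$ is realized by a point of $Z(f)$ that is free over $B$.
\end{itemize}

A \textbf{strong embedding} is an $L$-elementary map that preserves $A$ and its complement and has strong image.

\begin{prop}\label{prop:rich}
Let $B\subseteq C$ be countable strong subsets of a coloured model. Every strong embedding of $B$ into an $\aleph_1$-saturated model of $T_\alpha$ extends to a strong embedding of $C$.
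\end{prop}
\begin{proof}
Identify $B$ with its image. Let $\Sigma(C/B)$ be the following set of formulas over $B$, in variables for the elements of $C$:
\begin{itemize}
\item the $L$-type of $C$ over $B$;
\item the statements saying which tuples from $C$ are coloured and which are not;
\item for each $C$-definable rigid set, the statement that lists its solutions.
\end{itemize}
By Lemma \ref{lem:rigid}, the realizations of $\Sigma(C/B)$ are exactly the strong embeddings of $C$ over $B$.

Let $\Sigma_0\subseteq\Sigma(C/B)$ be finite. Take a finite extension $C_0\subseteq C$ of $B$ containing all elements mentioned in $\Sigma_0$, and let $(U,f,u)$ describe $C_0$. Let $u'\in Z(f)$ be free over $B$ and have the same $L$-type over $B$ as $u$. Such a point exists by ($*$). Then $u\mapsto u'$ induces a strong embedding of $C_0$ onto $B\gen{u'}$.

This embedding satisfies $\Sigma_0$. Indeed, if $Y$ is rigid and $C_0$-definable, then all solutions of its image lie in the strong set $B\gen{u'}$, so they are images of solutions of $Y$. Hence $\Sigma(C/B)$ is finitely satisfiable.
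\end{proof}

\begin{cor}\label{cor:qe}
Any two models of $T_\alpha$ are elementarily equivalent. Strong embeddings of countable strong sets between models of $T_\alpha$ are $L_A$-elementary.
\end{cor}
\begin{proof}
Strong sets remain strong in elementary extensions, so we may assume that the models are $\aleph_1$-saturated. By Proposition \ref{prop:rich}, the strong embeddings of countable strong sets form a back-and-forth system. It contains the isomorphism between the two copies of $\dcl(\emptyset)$.
\end{proof}

\subsection*{Definable sets}
Let $\M$ be a monster model of $T_\alpha$.

\begin{defn}
Let $X$ be $L_A$-definable. A \textbf{piece} of $X$ over $B$ consists of a configuration $(U,f)$ over $B$, a $B$-definable $C^1$ map $g$ on $U$, and a finite set $\cY$ of $B$-definable families of rigid sets, such that:
\begin{itemize}
\item[(a)] each $(g,f_I)$ has constant rank $r(g,I)\ge\delta(f)+\alpha|I|$;
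\item[(b)] $g(u)\in X$ for every $\cY$-regular $u\in Z(f)$.
\end{itemize}
A \textbf{cover} of $X$ is a finite collection of pieces of $X$ such that $X$ is contained in the union of the sets $g(Z(f))$.
\end{defn}
For given defining formulas, being a cover of $X$ is a first-order condition on the parameters.

\begin{prop}\label{prop:cover}
If $X$ is $L_A$-definable in $\M$ over a countable strong set $B$, then $X$ has a cover over $B$.
\end{prop}
\begin{proof}
By compactness it is enough to find, for each $x\in X$, a piece over $B$ with $x\in g(Z(f))$. Let $C=\hull(Bx)$. By Corollary \ref{cor:qe}, every realization of $\Sigma(C/B)$ sends $x$ into $X$. So some finite $\Sigma_0\subseteq\Sigma(C/B)$ already forces this.

Choose an intrinsic extension $C_0$ of $B\gen x$ containing all elements mentioned in $\Sigma_0$. Let $(U,f,u)$ describe $C_0$, and write $x=g(u)$ with $g$ $B$-definable. After shrinking $U$, we may assume that $g$ is $C^1$ and that each $(g,f_I)$ has constant rank $\rk(xf_I(u)/B)$. By Lemma \ref{lem:delta}(2),
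\[
r(g,I)-\alpha|I|\ge\delta(B\gen{xf_I(u)}/B)\ge\delta(C_0/B)=\delta(f).
\]
This is (a).

Suppose that $u'\in Z(f)$ has the $L$-type of $u$ over $B$ and is regular for all $B$-definable families of rigid sets. It is free by Lemma \ref{lem:free}. As in the proof of Proposition \ref{prop:rich}, it yields a realization of $\Sigma_0$, and so $g(u')\in X$. By compactness, one formula of the $L$-type and finitely many families suffice for this conclusion. Shrinking $U$ into the interior of the set defined by that formula gives (b).
\end{proof}

\section{The zero-one law}\label{sec:law}

\subsection*{Typical sets are models}
Let $A$ be typical. Then $(\cR,A)$ is a coloured model, and we compute hulls and $d$ in it.

\begin{lem}\label{lem:local}
Let $B\subseteq\R$ be countable. Let $(U,f)$ be a configuration over $B$, let $g$ be a $B$-definable map on $U$, and let $u_0\in U$ be generic over $B$. There are arbitrarily small boxes $U_0\subseteq U$ around $u_0$, with rational vertices, such that $g$ is Lipschitz on $U_0$ and both conclusions of Theorem \ref{thm:chart} hold for $Z(f)\cap U_0$. The ranks are those at $u_0$.
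\end{lem}
\begin{proof}
Write $f$ and $g$ as $\emptyset$-definable maps of $(u,b)$, evaluated at a $\dcl$-independent tuple $b$ from $B$. Then $(u_0,b)$ is generic over $\emptyset$. Near this point the maps are $C^1$ and all ranks of partial Jacobians are constant. The values $f_i(u_0,b)$ are distinct. So sufficiently small rational boxes around $u_0$ and $b$ give one of the charts in the definition of a typical set.
\end{proof}

\begin{lem}\label{lem:small}
Let $B\subseteq\R$ be countable and strong, and let $t\in\R$. The set of $x\in\R^m$ with $d(x/B)<t$ is a countable union of sets of upper box dimension less than $t$.
\end{lem}
\begin{proof}
Such an $x$ lies in a finite extension $C$ with $\delta(C/B)<t$. Let $(U,f,u)$ describe $C$, and write $x=g(u)$ with $g$ $B$-definable. By Lemma \ref{lem:local}, $x$ lies in a set $g(Z(f)\cap U_0)$ that is a countable union of sets of upper box dimension at most $\delta(f)<t$. There are only countably many triples $(f,g,U_0)$.
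\end{proof}

The next proposition connects the two halves of the paper.

\begin{prop}\label{prop:generic}
Let $B$ be the hull of a finite subset of $\R$. Let $(U,f)$ be a configuration over $B$, and let $g$ be a $B$-definable $C^1$ map on $U$ such that each $(g,f_I)$ has constant rank. There is a nonzero finite measure $\nu$ on $Z(f)$ such that:
\begin{enumerate}
\item $\nu$-almost every point is free over $B$;
\item $g^{-1}(S)$ is $\nu$-null whenever $\dim_HS<\min_I(r(g,I)-\alpha|I|)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $u_0\in U$ generic over $B$, and let $U_0$ and $\nu$ be given by Lemma \ref{lem:local}. Then (2) holds.

If $\alpha$ is rational, we take one precaution in choosing $U_0$. The values of $\delta(\,\cdot\,/\dcl(\emptyset))$ then lie in a discrete subset of $[0,\infty)$. By Lemma \ref{lem:delta}(2), $B$ has finite rank, so $A(B)$ is finite. Each $f_i(u_0)$ has positive rank over $B$. We may therefore choose $U_0$ so that no $f_i$ takes a value in $A(B)$ on $U_0$.

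Sets of Hausdorff dimension less than $\delta(f)$ are $\nu$-null. So by Lemma \ref{lem:small}, $\nu$-almost every $u$ satisfies $d(u/B)\ge\delta(f)$. Fix such a $u\in Z(f)\cap U_0$, and let $I=\{i:f_i(u)\in B^n\}$. By \eqref{eq:upper}, $r(I)=\alpha|I|$. If $\alpha$ is irrational, this forces $I=\emptyset$. If $\alpha$ is rational, then $I=\emptyset$ by the choice of $U_0$.

Let $F$ be a finite set of coloured points outside $A(B)\cup\{f_1(u),\dots,f_k(u)\}$. Then
\[
m-\alpha k\le d(u/B)\le\delta(B\gen{uF}/B)\le\rk(u/B)+\rk(F/Bu)-\alpha k-\alpha|F|.
\]
Taking $F=\emptyset$ shows that $u$ is generic over $B$. The inequality now reads $\rk(F/Bu)\ge\alpha|F|$. Hence $B\gen u$ has no further coloured points and is strong.
\end{proof}

\begin{cor}\label{cor:model}
If $A$ is typical, then $(\cR,A)\models T_\alpha$.
\end{cor}
\begin{proof}
Given an instance of (T3), let $B$ be the hull of its parameters. Proposition \ref{prop:generic}, with $g=0$, gives a point that is free over $B$. It is regular by Lemma \ref{lem:free}.
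\end{proof}

\subsection*{Proof of Theorem C}
By Corollaries \ref{cor:qe} and \ref{cor:model}, $T_\alpha$ is consistent and complete, and it holds almost surely. If $\alpha$ is computable, then the relation $r\ge\alpha k$ on $\N^2$ is decidable. If $T$ is decidable too, then $T_\alpha$ is recursively axiomatized, and hence decidable. For the remaining claims we work in $\M$.

\emph{Closures.} Take a cover of $X$. Then $X$ is contained in the union of the sets $g(U)$. For each piece, $g$ is continuous and the regular points are dense in $U$, so $g(U)$ is contained in the closure of $X$. Thus $X$ has the same closure as the $L$-definable set $\bigcup g(U)$. Since the existence of a cover with given formulas is first-order, this holds in every model. This proves (1).

\emph{Formulas.} Call the formulas $\exists y\in A^e\,\theta(x,y)$ \emph{special}. By compactness it suffices to show that tuples $x,x'$ satisfying the same special formulas have the same type.

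The set $\hull(x)$ is generated by $x$ and its coloured points. So by saturation there is an $L$-elementary map $\sigma$ on $\hull(x)$ that sends $x$ to $x'$ and coloured points to coloured points. It sends solutions of a rigid set to solutions of the image set, so its range lies in $\hull(x')$. Let $\tau$ be such a map in the opposite direction.

The map $\tau\sigma$ fixes $x$. If it fixes the parameters of a rigid set, then it permutes the finitely many solutions while preserving their lexicographic order, so it fixes them. By induction $\tau\sigma$ is the identity, and likewise $\sigma\tau$. Hence $\sigma$ is a strong embedding, and Corollary \ref{cor:qe} gives (2).

\emph{NIP.} We first prove a lemma.

\begin{lem}\label{lem:amalg}
Let $B\subseteq D$ be strong, let $c$ be a finite tuple, and let $C=\hull(Bc)$. Suppose that $C\cap D=B$ and $d(c/D)=d(c/B)$. Then $E=\dcl(C\cup D)$ is strong, and $A(E)=A(C)\cup A(D)$.
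\end{lem}
\begin{proof}
Otherwise there is a finite set $F$ of coloured points outside $A(C)\cup A(D)$ such that $\eta:=\alpha|F|-\rk(F/E)>0$. By Lemma \ref{lem:delta}(3), there is an intrinsic extension $C_0$ of $B\gen c$ with $\delta(C_0/B)<d(c/B)+\eta$ and $\rk(F/DC_0)=\rk(F/E)$. The new coloured points of $C_0$ lie outside $D^n$, because $C\cap D=B$. Therefore
\[
d(c/D)\le\delta(D\gen{C_0F}/D)\le\delta(C_0/B)-\eta<d(c/B),
\]
a contradiction.
\end{proof}

Let $(a_i)_{i<\omega_1}$ be an $L_A$-indiscernible sequence of finite tuples, and let $c$ be a finite tuple. It suffices to show that the type of $a_ic$ is eventually constant; see \cite[Chapter 2]{Sim}. Put
\[
B_\lambda=\hull(a_i:i<\lambda),\qquad C_\lambda=\hull(B_\lambda c),\qquad B_\infty=\bigcup_{\lambda<\omega_1} B_\lambda.
\]
The $B_\lambda$ and the $C_\lambda$ form continuous chains of countable sets. So $C_\lambda\cap B_\infty=B_\lambda$ for unboundedly many $\lambda$. The real numbers $d(c/B_\lambda)$ are nonincreasing, and hence eventually constant. Fix $\lambda$ with $C_\lambda\cap B_\infty=B_\lambda$ beyond the point where they become constant.

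For $i\ge\lambda$, let $D_i=\hull(B_\lambda a_i)$. Since $B_\lambda\subseteq D_i\subseteq B_{i+1}$, Lemma \ref{lem:amalg} applies. So $\dcl(C_\lambda\cup D_i)$ is strong, and its coloured points are those of $C_\lambda$ and those of $D_i$.

Hulls are contained in $L_A$-definable closures. Thus $(a_i)_{i\ge\lambda}$ is indiscernible over $B_\lambda$, and one countable list of functions, $L_A$-definable over $B_\lambda$, turns each $a_i$ into an enumeration $\bar a_i$ of $D_i$. The sequence $(\bar a_i)_{i\geq\lambda}$ is indiscernible. As $T$ is o-minimal, it is NIP. There are countably many $L$-formulas over $C_\lambda$, so the $L$-type of $\bar a_i$ over $C_\lambda$ is eventually constant.

For large $i$ and $j$, the map that fixes $C_\lambda$ and sends $\bar a_i$ to $\bar a_j$ therefore extends to a strong embedding of $\dcl(C_\lambda\cup D_i)$ onto $\dcl(C_\lambda\cup D_j)$. By Corollary \ref{cor:qe}, $a_ic$ and $a_jc$ have the same type. This completes the proof of Theorem C.\qed

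\section{Dimension coincidence}\label{sec:dim}

\subsection*{The dimension of a definable set}
Let $X$ be $L_A$-definable in $\M$ over a countable strong set $B$. Recall that $d(X)=\sup_{x\in X}d(x/B)$.

\begin{prop}\label{prop:d}
Let $X$ be nonempty. For every cover of $X$ over $B$, the number $d(X)$ is the largest of the values $\delta(f)$ of its pieces. The supremum defining $d(X)$ is attained, and it does not depend on $B$.
\end{prop}
\begin{proof}
If $x=g(u)$ with $u\in Z(f)$, then $d(x/B)\le\delta(f)$ by \eqref{eq:upper}.

Conversely, given a piece, use ($*$) to choose $u\in Z(f)$ free over $B$. Then $x=g(u)\in X$ by Lemma \ref{lem:free} and (b). As $B\gen u$ is strong, Lemma \ref{lem:delta}(1) shows that $d(x/B)$ is the infimum of $\delta(E/B)$ over the $\dcl$-closed sets $E$ with $B\gen x\subseteq E\subseteq B\gen u$. The new coloured points of such an $E$ are the entries of $f_I(u)$ for some $I$. By (a),
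\[
\delta(E/B)\ge r(g,I)-\alpha|I|\ge\delta(f).
\]
So $d(x/B)=\delta(f)$.

Finally, a cover over $B$ is a cover over every larger strong set, and any two countable strong sets lie in a third.
\end{proof}

\begin{cor}\label{cor:family}
For an $L_A$-definable family $(X_b)$ in $\M$, the function $b\mapsto d(X_b)$ takes finitely many values. Its level sets are $L_A$-definable over the parameters of the family.
\end{cor}
\begin{proof}
Fix $b$ and a cover of $X_b$, the empty cover if $X_b=\emptyset$. Let $\varphi(b')$ say that, for some choice of parameters, the same formulas define a cover of $X_{b'}$. Then $\varphi(b)$ holds. By Proposition \ref{prop:d}, $\varphi(b')$ implies $d(X_{b'})=d(X_b)$. By compactness, finitely many such formulas cover the parameter space.
\end{proof}

\begin{cor}\label{cor:fiber}
Let $h:X\to X'$ be an $L_A$-definable surjection in $\M$. Then $d(X')\le d(X)$. If every fiber of $h$ has $d$-dimension $e$, then $d(X)=d(X')+e$.
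\end{cor}
\begin{proof}
Let everything be definable over a countable strong set $B$. Let $x\in X$ and $x'=h(x)$. The singleton $\{x'\}$ is $L_A$-definable over $\hull(Bx)$. Its dimension is $0$, as we see by computing it over a strong set containing $x'$. So $d(x'/\hull(Bx))=0$. By Lemma \ref{lem:delta}(4),
\[
d(x/B)=d(xx'/B)=d(x'/B)+d(x/\hull(Bx')).
\]
The fiber over $x'$ is $L_A$-definable over $\hull(Bx')$. Both claims follow by maximizing first over each fiber and then over $x'$.
\end{proof}

\subsection*{Proof of Theorem D}
Let $A$ be typical, and regard $(\cR,A)$ as an elementary substructure of $\M$. Let $X$ be a nonempty set definable in $(\cR,A)$. Let $B\subseteq\R$ be the hull of its parameters. By Proposition \ref{prop:cover}, the extension of $X$ to $\M$ has a cover over $B$. The same formulas define a cover of $X$ in $(\cR,A)$. By Proposition \ref{prop:d}, $d(X)$ is the largest value $\delta(f)$ in this cover.

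By \eqref{eq:upper}, every $x\in X$ satisfies $d(x/B)\le d(X)$. Lemma \ref{lem:small} then gives $\dim_PX\le t$ for all $t>d(X)$. So $\dim_PX\le d(X)$.

Now take a piece with $\delta(f)=d(X)$, and let $\nu$ be given by Proposition \ref{prop:generic}. Almost every point is free, and hence regular. By (b), $g^{-1}(X)$ has full $\nu$-measure. Proposition \ref{prop:generic}(2) and (a) give
\[
\dim_HX\ge\min_I\big(r(g,I)-\alpha|I|\big)\ge\delta(f)=d(X).
\]
Since $\dim_HX\le\dim_PX$, the theorem follows.\qed

\subsection*{Proof of Theorem B}
Part (1) follows from Theorem D and Proposition \ref{prop:d}. Part (2) follows from Theorem D and Corollary \ref{cor:family}. By Corollary \ref{cor:family}, the hypothesis on the fibers in (3) is first-order, so it passes to $\M$. Now apply Corollary \ref{cor:fiber}.\qed

\subsection*{Proof of Theorem A}
Let $\cR$ be the real field, let $\alpha=n-\gamma$, and let $A$ be typical. The single piece with $m=n$, $k=1$, $f_1=g=\mathrm{id}$ and $\cY=\emptyset$ covers $A$. So $\dim_HA=n-\alpha=\gamma$.

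Claims (1) and (3) follow from Theorem C and the decidability of the real field. The set $A$ and all semialgebraic sets are $\sigma$-compact. Hence special formulas define $\sigma$-compact sets, and Theorem C(2) gives claim (2).\qed

\section{Examples}\label{sec:ex}

Throughout this section $\cR$ is the real field and $A$ is typical.

\subsection*{Subsets of the line}
Let $n=1$ and $\gamma=1-\alpha$. If $\gamma\ge\frac12$, then $u\mapsto(u,u-t)$ is a configuration for each $t\ne0$. Hence $A\cap(A+t)$ is dense and has dimension $2\gamma-1$ for \emph{every} $t\ne0$. If $\gamma<\frac12$, the image of this map is rigid, and so $A\cap(A+t)$ is finite for every $t\ne0$.

More generally, let $m,k\ge1$ satisfy $0\le m-\alpha k\le1$. Choose distinct linear forms $f_1,\dots,f_k,g$ on $\R^m$ in general position, and let $U$ be the set where the $f_i$ take distinct values. Then
\[
r(I)=\min(m,|I|),\qquad r(g,I)=\min(m,|I|+1).
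\]
These data, with $\cY=\emptyset$, form a piece that covers $g(Z(f))$. So this subset of $\R$ has dimension $m-\alpha k$. For irrational $\alpha$ these values are dense in $[0,1]$.

\subsection*{Sparse random graphs}
Let $n=2$ and let $\alpha<1$ be irrational. Join $x<y$ by an edge if $(x,y)\in A$.

\begin{cor}
This graph on $\R$ is a model of the almost sure theory of $G(N,N^{-\alpha})$.
\end{cor}
\begin{proof}
For a finite graph $H$, let $\delta(H)$ be the number of vertices minus $\alpha$ times the number of edges. By Laskowski \cite{Las}, the theory is axiomatized by two schemes. The first says that $\delta\ge0$ on finite subgraphs, and it follows from (T2). The second concerns finite graphs $H\subseteq H'$ such that $\delta(H'')\ge\delta(H)$ for all intermediate graphs $H''$. It says that every induced copy of $H$ extends to an induced copy of $H'$.

Given a copy of $H$, let $U$ be the set of increasing tuples $u$ that lie above all its vertices, with one coordinate for each new vertex. Let $f$ list the new edges as increasing pairs. Then $r(I)$ is the number of new vertices on the edges in $I$, which is at least $\alpha|I|$. So $(U,f)$ is a configuration. A point that is free over the hull of the given copy has exactly the required edges, and one exists by Proposition \ref{prop:generic}.
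\end{proof}

\subsection*{Coloured fields}
Let $n=2$ and identify $\R^2$ with $\C$. Write $\td$ for transcendence degree. For algebraically closed fields $K\subseteq K'$ with a set of coloured elements, call $K$ \textbf{self-sufficient} in $K'$ if $2\td(F/K)\ge\alpha|F|$ for every finite coloured $F\subseteq K'\setminus K$.

\begin{cor}\label{cor:black}
In $(\C,+,\cdot,A)$, the algebraic numbers are uncoloured and form a self-sufficient subfield. Let $K\subseteq\C$ be self-sufficient, and let $K'$ be an abstract coloured extension in which $K$ is self-sufficient. Suppose both fields are algebraically closed of finite transcendence degree. Then $K'$ embeds over $K$, preserving colours, onto a self-sufficient subfield of $\C$.
\end{cor}
\begin{proof}
For a real closed $D\subseteq\R$ and finite $F\subseteq\C$ we have $2\td(F/D[i])\ge\rk(F/D)$. With (T2), this gives the first claim.

Let $B$ be the hull of the real and imaginary parts of a transcendence basis of $K$, so that $K\subseteq B[i]$. Let $x$ list a transcendence basis of $K'$ over $K$ and the finitely many coloured elements of $K'\setminus K$. Near a point generic over $B[i]$, the locus of $x$ over $K$ is the graph of a holomorphic algebraic map of the basis coordinates. The coloured coordinates give a configuration over $B$ with $m=2\td(K'/K)$ and $r(I)=2\td(x_I/K)\ge\alpha|I|$.

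Let $u$ be free over $B$. The corresponding point of the locus generates over $K$ an algebraically closed field $K''\subseteq B\gen u[i]$ that is a copy of $K'$. It is algebraically independent from $B[i]$ over $K$, so it has the right colours.

Let $F\subseteq A\setminus K''$ be finite. Put $F_1=F\cap B[i]$ and $F_2=F\setminus F_1$. Then $F_2$ is disjoint from $B\gen u[i]$, and
\[
2\td(F/K'')\ge2\td(F_1/K)+\rk(F_2/B\gen u)\ge\alpha|F|.\qedhere
\]
\end{proof}

For $\alpha=1$, Corollary \ref{cor:black} says that $(\C,+,\cdot,A)$ is a rich black field. Poizat \cite{Poi} constructed such fields abstractly and showed that they have Morley rank $\omega\cdot2$, with a predicate of rank $\omega$. Here the field and the predicate have Hausdorff dimensions $2$ and $1$.

\subsection*{Questions}
Our examples are random, and we have not examined tameness conditions stronger than NIP.

\begin{ques}
Let $\tau>2$, and let $J_\tau$ be the set of reals $x$ such that $|x-a/q|<q^{-\tau}$ for infinitely many rationals $a/q$. Is every closed set definable from $J_\tau$ semialgebraic?
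\end{ques}

\begin{ques}
Can a distal expansion of the real field define a Borel set of non-integer Hausdorff dimension?
\end{ques}

\end{document}
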